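\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde O}
\newcommand{\Pre}{\operatorname{Pre}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Vor}{\operatorname{Vor}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}

\title{Computing the Exact Diameter in Truly Subquadratic Time\\ for Disk and Pseudo-Disk Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The diameter of a geometric intersection graph can be found in truly subquadratic time for unit disks and for axis-parallel squares. Under SETH, this is impossible for unit segments and for congruent triangles. For disks of arbitrary radii, and more generally for pseudo-disks, a truly subquadratic algorithm has been conjectured, but only approximations were known.

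We compute the exact diameter of a disk graph with arbitrary radii in $O(n^{15/8+\eps})$ expected time. This also improves the bound $n^{2-1/18+o(1)}$ for unit disks. We then prove the conjecture for all pseudo-disks of constant complexity, with expected time $O(n^{2-1/23+\eps})$ and no assumption on fatness, size, or ply. There are two main ingredients. First, the balls of a pseudo-disk graph cut only $O(m^3)$ subsets out of any $m$ vertices, although their VC-dimension is $4$. We prove this tight bound by simulating breadth-first search with a gossip process on a planar graph. Second, we give fast algorithms to test which objects meet every set of a slowly changing sequence. Within the same time bounds we obtain all eccentricities and an exact distance oracle with constant query time.
\end{abstract}

\section{Introduction}

A set $V$ of $n$ regions in the plane defines an \emph{intersection graph}, in which two regions are adjacent when they have a common point. Closed disks give the \emph{disk graphs}, and disks of one radius give the \emph{unit-disk graphs}. If the regions are topological disks whose boundaries pairwise cross at most twice, we get the \emph{pseudo-disk graphs}. These graphs may have $\Theta(n^2)$ edges. Nevertheless, a breadth-first search takes near-linear time, even for pseudo-disks~\cite{BJL26}, so the diameter can be found in near-quadratic time.

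Whether one can do polynomially better depends on the shapes. Bringmann et al.~\cite{BKKNP22} showed that the Strong Exponential Time Hypothesis (SETH) forbids it for unit segments and for congruent equilateral triangles. For unit disks, Chang, Gao, and Le~\cite{CGL24} computed the diameter up to an additive error of $1$ in $\Ot(n^{2-1/18})$ time. Chan, Chang, Gao, Kisfaludi-Bak, Le, and Zheng~\cite{CCGKLZ25} then removed the error, in time $n^{2-1/18+o(1)}$. Their data structure needs the radii to be equal, and the following question has remained open~\cite{BJL26}.

\begin{question}\label{q:disk}
Is there a truly subquadratic algorithm for the exact diameter of disk graphs with arbitrary radii?
\end{question}

The conjecture recorded in~\cite{CGL24} goes further: the pseudo-disk property alone should suffice. The strongest result in this direction is due to de Berg, Jansen, and Lamme~\cite{BJL26}, who achieve additive error $2$ in $\Ot(n^{2-1/14})$ expected time.

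\begin{question}\label{q:pseudo}
Is there a truly subquadratic algorithm for the exact diameter of intersection graphs of pseudo-disks of constant complexity?
\end{question}

All of these algorithms rely on the fact that the balls of a pseudo-disk graph have VC-dimension at most $4$~\cite{CGL24}. They use it through the Sauer--Shelah bound of $O(m^4)$ on the number of subsets that balls cut out of $m$ vertices. The value $4$ is attained, but this does not show that the exponent is right.

\begin{question}\label{q:shatter}
How many subsets of $m$ vertices can the balls of a pseudo-disk graph cut out?
\end{question}

\subsection{Main Results}

We answer all three questions. Graphs are unweighted and connected, algorithms are Las Vegas, and $\eps>0$ is an arbitrary constant. We begin with disks.

\begin{theorem}\label{thm:disk}
The diameter, all eccentricities, and the sum of all distances of the intersection graph of $n$ disks of arbitrary radii can be computed exactly in $O(n^{15/8+\eps})$ expected time.
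\end{theorem}

Already for unit disks, the saving in the exponent grows from $1/18$ to $1/8$ for the diameter, and from $1/20$ to $1/8$ for eccentricities~\cite{CCGKLZ25}. Next we turn to pseudo-disks. A pseudo-disk has \emph{constant complexity} if its boundary consists of $O(1)$ algebraic arcs of constant degree.

\begin{theorem}\label{thm:pseudo}
The diameter, all eccentricities, and the sum of all distances of the intersection graph of $n$ pseudo-disks of constant complexity can be computed exactly in $O(n^{2-1/23+\eps})$ expected time.
\end{theorem}

The exponent does not depend on the number of arcs or on their degree. Both algorithms rest on the answer to Question~\ref{q:shatter}, which we prove with additive weights.

\begin{theorem}\label{thm:cubic}
Let $s_1,\dots,s_m$ be vertices of a pseudo-disk graph, not necessarily distinct, and let $w_1,\dots,w_m$ be integers. As $v$ ranges over the vertices and $\ell$ over the integers, there are $O(m^3)$ distinct sets
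\[
\{\,i : d(v,s_i)+w_i\le \ell\,\}.
\]
\end{theorem}

This is tight for balls of radius $1$ in disk graphs, since disks cut $\Theta(m^3)$ subsets out of $m$ points in general position. Finally, we obtain distance oracles.

\begin{theorem}\label{thm:oracle}
An exact distance oracle with $O(1)$ query time can be built for disk graphs within the time of Theorem~\ref{thm:disk}, and for pseudo-disk graphs within the time of Theorem~\ref{thm:pseudo}. If the construction time is not restricted, every pseudo-disk graph has such an oracle of size $O(n^{11/6})$.
\end{theorem}

For comparison, the exact oracle of~\cite{CCGKLZ25} for unit disks has size and construction time $n^{2-1/20+o(1)}$. The oracle of~\cite{BJL26} for pseudo-disks has size $O(n^{2-1/13})$ and additive error $2$.

\subsection{Technical Ideas}

The outline of our algorithm comes from Chan et al.~\cite{CCGKLZ25}. We cut the graph into pieces of small diameter. For each piece, we order all $n$ sources so that consecutive sources see nearly the same distances inside the piece, up to a common shift. Orders of this kind go back to Chazelle and Welzl~\cite{CW89}. We then treat $k$ consecutive sources at once, in one search. Most vertices lie on the same level for all $k$ sources. The difficulty is to confirm this without spending time $k$ on each vertex, since a vertex may have a different parent for every source. This leads to the following problem. It is a batched form of the rainbow queries that Chan et al.\ used for squares.

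\begin{definition}[Rainbow test]\label{def:rainbow}
The input is a set $X$ of objects and a sequence $Y_1,\dots,Y_k$ of sets of other objects. An object $x\in X$ \emph{passes} if it meets a member of every $Y_t$, and otherwise it \emph{fails}. The task is to find the objects that pass. A \emph{run} is an object together with a maximal interval of indices $t$ for which it lies in $Y_t$. We write $N\ge1$ for the number of runs.
\end{definition}

\paragraph{Counting balls by gossip.}
In a planar graph, Voronoi cells are connected, and this limits how three sites can interact~\cite{Kle89,Cab19,GKMSW21}. In a pseudo-disk graph, shortest paths from different sites cross one another, and the argument does not apply directly. We recover it in a different planar graph, whose vertices pass rumors to their neighbors over time. Each vertex ranks the rumors by their order of arrival, and the Voronoi cells of these rankings are connected. We then show that such a process can reproduce all balls of a pseudo-disk graph exactly. For this we shrink the pseudo-disks by the cell bypassing of Raman and Ray~\cite{RR20}, and play the shrinking backward and forward.

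\paragraph{Rainbow tests for disks.}
For disks, the test asks for the values of a farthest-color Voronoi diagram with additive weights. Following Huttenlocher, Kedem, and Sharir~\cite{HKS93}, we look at the diagram from the center of one disk at a time, where it is described by functions of a single angle. A shallow tree over the indices, similar to the one used for unit disks in~\cite{CCGKLZ25}, lets us pay for runs instead of for all members of all sets. Below, $\Ot$ hides polylogarithmic factors in $n$, and $O^*$ hides a factor $n^{\eps}$.

\begin{lemma}\label{lem:rainbow-disk}
A rainbow test on disks takes $O^*(|X|+kN)$ time.
\end{lemma}

\paragraph{Rainbow tests for pseudo-disks.}
Pseudo-disks have no centers and no distance functions, so we verify witnesses instead. We give each $x$ a random witness in each $Y_t$ that it meets. The gossip argument shows that few combinations of witnesses arise. Hence $X$ can be ordered so that long stretches share a witness, and one intersection-counting query confirms a whole stretch.

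\begin{lemma}\label{lem:rainbow-pseudo}
A rainbow test on pseudo-disks of constant complexity takes $O^*(k^{2/3}|X|+k^2N+k\varphi)$ expected time, where $\varphi$ is the number of objects that fail.
\end{lemma}

\subsection{Additional Related Work}

\paragraph{Planar graphs.}
Cabello~\cite{Cab19} gave the first truly subquadratic diameter algorithm for planar graphs, and Gawrychowski et al.~\cite{GKMSW21} improved it to $\Ot(n^{5/3})$. Li and Parter~\cite{LP19} bounded the number of distance patterns on a face using VC-dimension. Fredslund-Hansen, Mozes, and Weimann~\cite{FMW26} recently lowered that bound from cubic to quadratic, and obtained an $\Ot(n^{8/5})$ algorithm for unweighted planar graphs. See also~\cite{ZP26}.

\paragraph{Bounded VC-dimension.}
Orders with few changes were brought to the diameter problem by Ducoffe, Habib, and Viennot~\cite{DHV22}, and developed by Duraj, Konieczny, and Pot\k{e}pa~\cite{DKP24}. Le and Wulff-Nilsen~\cite{LW24} extended distance patterns to minor-free graphs. For intersection graphs of constant diameter, faster algorithms are known in some cases~\cite{CCGKLZ26}.

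\paragraph{Pseudo-disk hypergraphs.}
Aronov, Donakonda, Ezra, and Pinchasi~\cite{ADEP21} studied the subsets of $m$ pseudo-disks that are met by another pseudo-disk of the same family. They proved that $O(m\tau^3)$ of these subsets have size at most $\tau$. Remark~\ref{rem:shallow} improves this to $O(m\tau^2)$.

\section{Shatter Function of Pseudo-Disk Graphs}

\subsection{Pseudo-Disk Graphs}

A family of \emph{pseudo-disks} is a finite set $V$ of closed Jordan domains, any two of whose boundaries are disjoint or cross properly at exactly two points. We identify the regions with the vertices of their intersection graph $G$, and write $d(\cdot,\cdot)$ for the hop distance. As usual, we assume general position: no three boundaries have a common point, and no endpoint of a boundary arc lies on another boundary. For disks this is no restriction, since enlarging the radii by distinct infinitesimals does not change $G$. Only the topology matters in this section, so here we take all curves to be polygonal.

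We will need one standard estimate. Let $J\subseteq V$. Call two members of $J$ \emph{$\tau$-close} if some $x\in V$ meets both of them and meets at most $\tau$ members of $J$ in total.

\begin{lemma}\label{lem:close}
For $\tau\ge2$, there are $O(\tau|J|)$ pairs that are $\tau$-close.
\end{lemma}
\begin{proof}
The $2$-close pairs of any set of pseudo-disks form a planar graph~\cite{Kes20}. Following Clarkson and Shor~\cite{CS89}, keep each member of $J$ with probability $1/\tau$. A $\tau$-close pair becomes a $2$-close pair of the sample with probability at least $1/(4\tau^2)$. The sample has at most $3|J|/\tau$ such pairs in expectation.
\end{proof}

\subsection{Gossip in Planar Graphs}

Let $H$ be a connected plane graph and let $I$ be a set of $m\ge1$ \emph{items}. Each vertex of $H$ holds a set of items, initially empty, and never loses an item. A \emph{gossip process} is a finite sequence of steps of two kinds.
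\begin{itemize}
\item A \emph{birth} gives an item to one vertex. Every item is born exactly once.
\item A \emph{call} $q\to p$, along an edge of $H$, gives $p$ all items that $q$ holds.
\end{itemize}
A set $F\subseteq I$ \emph{occurs} if at some moment it is exactly the set held by some vertex.

\begin{lemma}[Sandwich lemma]\label{lem:sandwich}
Fix a gossip process and any graph $\Gamma$ on $I$. Let $T$ be the total number of vertices, edges, and triangles of $\Gamma$. There is a family $\mathcal S$ of $O(T)$ subsets of $I$ with the following property. Whenever $F$ occurs and $K\subseteq F$ is a clique of $\Gamma$, some $S\in\mathcal S$ satisfies $K\subseteq S\subseteq F$.

In particular, taking $\Gamma$ complete and $K=F$, only $O(m^3)$ sets occur.
\end{lemma}

\begin{proof}
Append calls to the process until every vertex holds every item. Let each vertex keep its items in a list. A newborn item goes to the end of the list. In a call $q\to p$, the items new to $p$ are appended in the order in which $q$ lists them. The final list at $p$ is a linear order $<_p$ on $I$, and every set that occurs is a prefix of one of these orders. Put $\Pre_p(a)=\{b: b<_p a\}$.

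\emph{Trees and cells.}
For an item $a$, let $r_a$ be its birthplace. For $p\ne r_a$, let the parent of $p$ be the vertex from which $p$ first received $a$. This defines a spanning tree $T_a$ of $H$ rooted at $r_a$. By the rule for appending,
\begin{equation}\label{eq:mono}
\Pre_q(a)\subseteq \Pre_p(a)\qquad\text{if $q$ is the parent of $p$ in $T_a$.}
\end{equation}
For $a\in J\subseteq I$, let $\Vor_J(a)$ be the set of vertices at which $a$ comes first among the items of $J$. By~\eqref{eq:mono}, this set is closed under taking parents in $T_a$. So it is empty or connected.

\emph{Bisectors.}
Fix an edge $ab$ of $\Gamma$, and let $E_{ab}$ be the set of edges of $H$ between $\Vor_{\{a,b\}}(a)$ and $\Vor_{\{a,b\}}(b)$. Suppose that $E_{ab}$ is nonempty. The two cells are connected and partition the vertices, so $E_{ab}$ is dual to a cycle. That is, some Jordan curve $\gamma$ crosses each edge of $E_{ab}$ once and avoids the rest of $H$. This orders $E_{ab}$ cyclically.

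For $e\in E_{ab}$, let $C_{ab}(e)$ be the set of common neighbors $c$ of $a$ and $b$ in $\Gamma$ such that $e$ has an endpoint in $\Vor_{\{a,b,c\}}(c)$. We claim that for each $c$, the edges $e$ with $c\in C_{ab}(e)$ form a cyclic interval.

Otherwise there are edges $e_1,e_2,e_3,e_4$ in cyclic order such that $c\in C_{ab}(e_i)$ exactly for $i=1,3$. Then $e_2$ and $e_4$ both join $\Vor_{\{a,b,c\}}(a)$ to $\Vor_{\{a,b,c\}}(b)$. Together with a path in each of these two cells, they form a cycle $Q$. This cycle crosses $\gamma$ only at $e_2$ and $e_4$, so $e_1$ and $e_3$ lie on opposite sides of $Q$. But both have an endpoint in $\Vor_{\{a,b,c\}}(c)$, which is connected and disjoint from $Q$. This contradiction proves the claim.

As $e$ goes around $E_{ab}$, each common neighbor therefore enters and leaves $C_{ab}(e)$ at most once. If $ab$ lies in $t$ triangles of $\Gamma$, then $C_{ab}(e)$ takes at most $2t+1$ values. Let $\mathcal S$ consist of the empty set, the sets $\{a\}\cup\Pre_{r_a}(a)$, and the sets $\{a,b\}\cup C_{ab}(e)$. Then $|\mathcal S|=O(T)$.

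\emph{The sandwich.}
Let $F$ be a prefix of $<_{p_0}$, and let $K\subseteq F$ be a nonempty clique. Let $a$ be the last item of $K$ in $<_{p_0}$, and put $K'=K\setminus\{a\}$. Walk from $p_0$ to $r_a$ in $T_a$. Initially $K'\subseteq\Pre_{p_0}(a)$. By~\eqref{eq:mono}, we have $\Pre_p(a)\subseteq F$ at every vertex $p$ of the walk. If $K'\subseteq\Pre_{r_a}(a)$, take $S=\{a\}\cup\Pre_{r_a}(a)$.

Otherwise the walk has an edge $e$, from a vertex $p$ to its parent $q$, with $K'\subseteq\Pre_p(a)$ and $K'\not\subseteq\Pre_q(a)$. Let $b$ be the last item of $K'\setminus\Pre_q(a)$ in the order $<_p$. Then $b<_p a$ and $a<_q b$, so $e\in E_{ab}$. Take $S=\{a,b\}\cup C_{ab}(e)$.

Every $c\in C_{ab}(e)$ precedes $a$ at $p$ or at $q$, so $S\subseteq F$. Now let $c\in K\setminus\{a,b\}$. If $c<_p b$, then $c<_p b<_p a$. If $b<_p c$, then the choice of $b$ gives $c<_q a<_q b$. In both cases $c\in C_{ab}(e)$. Hence $K\subseteq S$.
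\end{proof}

\subsection{Growing Pseudo-Disks by Gossip}

For a sequence $\Sigma$ of calls, let $\Out(p)$ be the set of vertices that would hold an item after $\Sigma$ if only $p$ held it before. Note that $p\in\Out(p)$.

\begin{lemma}\label{lem:grow}
For every family $V$ of pseudo-disks, there are a connected plane graph $H$, distinct vertices $h_y$ for $y\in V$, and a sequence $\Sigma$ of calls, such that:
\begin{enumerate}
\item[(i)] $\Out(h_x)\cap\Out(h_y)\neq\varnothing$ if and only if $x\cap y\ne\varnothing$;
\item[(ii)] if $p$ takes part in a call, then $\Out(p)\subseteq\Out(h_y)$ for some $y\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a family of Jordan domains in general position \emph{non-piercing} if $\operatorname{int}(y)\setminus z$ is empty or connected for all members $y,z$. Pseudo-disks are non-piercing. We first shrink $V$ to the empty family while keeping it non-piercing.

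\emph{Shrinking.}
Let $C$ be a cell of the current arrangement that lies in the largest number of regions. Every region that contributes a side to $C$ contains $C$, since otherwise the cell across that side would be deeper. So at each corner, $C$ occupies only the quadrant inside both regions. Also, $C$ has no hole, because the exterior of each region is connected and unbounded. Thus the closure $\overline C$ is a closed disk. If $\overline C$ is itself a region $y$, we delete $y$.

Otherwise $C$ has at least two sides, and consecutive sides come from different regions. No two regions $y,z$ contribute sides in the cyclic pattern $y,z,y,z$. Indeed, just across a side of $y$ we are in $\operatorname{int}(z)\setminus y$, and just across a side of $z$ we are in $\operatorname{int}(y)\setminus z$. These two sets are connected, disjoint, and outside $\overline C$, so they cannot alternate around it.

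It follows that some region contributes exactly one side. This is clear if no region repeats. If one does, take two sides of a common region that are as close as possible along the boundary of $C$, and take any side between them. Its region has no other side between them, by minimality, and none elsewhere, as there is no alternation.

Let $y$ contribute exactly one side, and let $C^+$ be a thin closed neighborhood of $\overline C$. Replace $y$ by the closure $y'$ of $y\setminus C^+$. The disk $y\cap C^+$ meets the boundary of $y$ in a single arc, so $y'$ is a Jordan domain. We check non-piercing against any other region $z$.
\begin{itemize}
\item If $z$ does not contain $C$, then $z$ avoids $C^+$. A homeomorphism of the plane that fixes $z$ takes $y$ to $y'$.
\item Suppose that $z$ contains $C$. Then $\operatorname{int}(y')\setminus z$ arises from $\operatorname{int}(y)\setminus z$ by shaving thin collars off its boundary, which preserves connectivity. The set $\operatorname{int}(z)\setminus y'$ is the union of $\operatorname{int}(z)\setminus y$ and $\operatorname{int}(z)\cap\operatorname{int}(C^+)$. Both are connected, and they overlap just across the side of $y$.
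\end{itemize}
Each deletion or replacement removes one cell of maximum depth and creates none of that depth or more. So the procedure ends with the empty family.

\emph{Growing.}
Overlay all curves that appear during the procedure, and let $H$ be the dual graph of the overlay. We call its vertices \emph{faces}. The faces inside any one cell of any stage induce a connected subgraph. For each $y$, add a pendant vertex $h_y$, attached to a face in the cell at which $y$ was deleted. Give $h_y$ the item $y$.

We now undo the shrinking steps in reverse order. We maintain that each face holds exactly the names of the current regions that contain it. Consider a step that modified $y$ at the cell $C$, and refer to the cells as they were before that step. To \emph{flood} a cell from one of its faces means to make calls outward along a spanning tree of its faces.
\begin{itemize}
\item To undo a deletion, let $h_y$ call its neighbor, and flood $C$ from there.
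\item To undo a replacement, note that every cell $C'\ne C$ inside $y$ has a face inside $y'$, which already holds the right set. Flood $C'$ from that face. Then take a side of $C$ that comes from a region other than $y$. The cell across it lies in $y$, and lies only in regions that contain $C$. Make a call across this side into $C$, and flood $C$.
\end{itemize}
In both cases, the faces that were missing $y$ gain it, and nothing else changes.

Let $\Sigma$ be the sequence of all these calls. Then $\Out(h_y)$ consists of $h_y$ and the faces inside $y$, which proves~(i). For~(ii), observe that every call above carries at least one item. If $p$ makes a call, let $y$ be an item that it holds at its first call. Anything that $p$ held at the start travels together with $y$, so $\Out(p)\subseteq\Out(h_y)$. If $p$ only receives calls, then $\Out(p)=\{p\}$, and $p$ ends up with some item $y$.
\end{proof}

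\subsection{Counting Balls and Patterns}

\begin{lemma}\label{lem:simulate}
In the setting of Theorem~\ref{thm:cubic}, there is a gossip process with items $1,\dots,m$ in which all the sets $\{i: d(v,s_i)+w_i\le\ell\}$ occur.
\end{lemma}

\begin{proof}
Write $d_i(v)=d(v,s_i)+w_i$. Take $H$ and $\Sigma$ from Lemma~\ref{lem:grow}. Let $\overline\Sigma$ be obtained from $\Sigma$ by reversing both the order and the direction of the calls. We perform one round for each $\ell$ from $\min_i w_i$ to $\max_{i,v}d_i(v)$. In round $\ell$, each item $i$ with $w_i=\ell$ is born at $h_{s_i}$. Then we run $\Sigma$, and then $\overline\Sigma$.

Fix an item $i$. We claim that the following hold just after the births of round $\ell$.
\begin{enumerate}
\item[(a)] The vertex $h_v$ holds $i$ if and only if $d_i(v)\le\ell$.
\item[(b)] If $p$ holds $i$, then $\Out(p)\subseteq\Out(h_y)$ for some $y$ with $d_i(y)\le\ell$.
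\end{enumerate}
Both are clear for $\ell\le w_i$. Suppose that they hold for some $\ell\ge w_i$. After $\Sigma$, the holders of $i$ are exactly
\[
W=\bigcup_{y:\,d_i(y)\le\ell}\Out(h_y).
\]
A chain of calls in $\overline\Sigma$ is the reverse of a chain in $\Sigma$. So after $\overline\Sigma$, a vertex $p$ holds $i$ if and only if $\Out(p)$ meets $W$. For $p=h_v$, property~(i) shows that this happens exactly when $d_i(v)\le\ell+1$. Any other holder $p$ takes part in a call, so property~(ii) gives some $x$ with $\Out(p)\subseteq\Out(h_x)$. Then $\Out(h_x)$ meets $W$, and hence $d_i(x)\le\ell+1$. This proves the claim.

By~(a), the desired sets occur at the vertices $h_v$. Values of $\ell$ outside our range give the empty set and the full set, which also occur.
\end{proof}

Theorem~\ref{thm:cubic} follows from Lemmas~\ref{lem:sandwich} and~\ref{lem:simulate}. The algorithms use the following consequence. The \emph{pattern} of a vertex $v$ with respect to a vertex $z$ is the function $f_v(x)=d(v,x)-d(v,z)$.

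\begin{corollary}\label{cor:patterns}
Let $A$ be a set of $m\ge1$ vertices within distance $\Delta\ge1$ of $z$. The patterns $f_v$ have $O(m^3\Delta^2)$ distinct restrictions to $A$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:cubic} to all pairs $(x,w)$ with $x\in A\cup\{z\}$ and $-\Delta\le w\le2\Delta$. It gives $O(m^3\Delta^3)$ sets. For a vertex $v$ and an integer $0\le j\le\Delta$, take $\ell=d(v,z)+j$. The resulting set is $\{(x,w): w\le j-f_v(x)\}$. Since $|f_v(x)|\le\Delta$, it determines $j-f_v(x)$ for each $x$. Since $f_v(z)=0$, it determines both $j$ and the restriction of $f_v$. So each restriction accounts for $\Delta+1$ different sets.
\end{proof}

\begin{remark}\label{rem:shallow}
Let $J$ be a set of $m$ pseudo-disks, and let $\Gamma$ join its $\tau$-close pairs. Lemma~\ref{lem:close}, applied to subsets of $J$, shows that $\Gamma$ is $O(\tau)$-degenerate. So $\Gamma$ has $O(m\tau^2)$ triangles. By Lemma~\ref{lem:sandwich} with $K=F$, only $O(m\tau^2)$ of the sets $\{y\in J: y\cap x\neq\varnothing\}$, for $x\in V$, have size at most $\tau$.
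\end{remark}

\section{Exact Diameter in Disk Graphs}\label{sec:diameter}

We describe the algorithm for disks and pseudo-disks together, and specialize to disks at the end. We use the real RAM, with constant-time operations on algebraic curves of constant degree. ``With high probability'' means with probability $1-n^{-c}$, for any desired constant $c$. Such events affect only the running time, which stays polynomial when they fail.

\paragraph{Subroutines.}
Geometry enters through four operations.
\begin{itemize}
\item \emph{Single-source distances} take $\Ot(n)$ expected time for pseudo-disks of constant complexity~\cite{BJL26}.
\item \emph{First neighbors.} Given a set $X$ and an ordered set $Y$, find for each $x\in X$ the first member of $Y$ that it meets, if any. This takes $\Ot(|X|+|Y|)$ expected time by Lemma~\ref{lem:first}.
\item \emph{Pools.} A pool is a set of objects that supports insertion and \emph{extraction}. Extraction by a set $Y$ removes and returns all members that meet a member of $Y$. We charge $\Ot(|Y|)$ for an extraction and $\Ot(\lambda)$ for an insertion, amortized and in expectation.
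\item \emph{Rainbow tests} take $O^*(\alpha|X|+\beta(N+\varphi))$ expected time, where $\varphi$ objects fail.
\end{itemize}
The costs $\lambda,\alpha\ge1$ and $\beta\geq k$ depend on the class of objects. The algorithm has integer parameters $\sigma$, $k$, and $\rho$, with $\sigma\le k\le n$ and $\sigma^2\rho^3=\Theta(n)$.

\paragraph{Decomposition and ordering.}
The next two lemmas are standard; compare~\cite{CCGKLZ25}. Given a partition of $V$ into \emph{pieces}, the \emph{boundary} $\partial P$ of a piece $P$ consists of its vertices that have a neighbor outside $P$. The other vertices of $P$ are \emph{interior}.

\begin{lemma}\label{lem:ldd}
In $\Ot(n\sigma)$ expected time, we can partition $V$ into $O(n/\sigma)$ pieces with $\sum_P|\partial P|=O(n/\sigma)$, and find for each piece $P$ a vertex $z_P$ within distance $\Delta=O(\sigma\log n)$ of all of $P$.
\end{lemma}

\begin{proof}
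We use the method of Miller, Peng, and Xu~\cite{MPX13}. Each vertex $u$ draws an exponential random variable $\xi_u$ of mean $\sigma$. With high probability, all of these are at most $\Delta$. Assign $v$ to the vertex $u$ that minimizes $d(u,v)-\xi_u$. The minimum is at most $0$, so $d(u,v)\le\Delta$. If $v$ is a boundary vertex, then the two smallest of these values differ by at most $2$. This has probability $O(1/\sigma)$ by~\cite[Lemma~4.4]{MPX13}. We repeat until both bounds hold. Since $G$ is connected, either there is only one piece or every piece has a boundary vertex.

The assignment is found by $\Delta$ rounds of Bellman--Ford. Each round is one first-neighbor computation, with $V$ sorted by the current labels. Two more such computations, with $V$ sorted by piece in increasing and in decreasing order, find the boundary vertices.
\end{proof}

\begin{lemma}\label{lem:order}
Consider at most $n$ vectors with $D\le n$ coordinates each. Suppose that for every $i\geq 1$ they take at most $Bi^\kappa$ distinct values on any $i$ coordinates, where $\kappa\ge2$ is a constant. Choose $r\le n$ coordinates independently and uniformly at random. Sort the vectors lexicographically by these coordinates, breaking ties arbitrarily. With high probability, the Hamming distances between consecutive vectors sum to
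\[
\Ot\big(D\,(Br^{\kappa-1}+M/r)\big),
\]
where $M$ is the number of consecutive pairs that are unequal.
\end{lemma}

\begin{proof}
By a union bound, with high probability any two vectors that agree on the first $i$ chosen coordinates have Hamming distance $\Ot(D/i)$, for every $i$. At most $Bi^\kappa$ consecutive pairs disagree somewhere among the first $i$ chosen coordinates. So the pairs whose first disagreement is at a position in $[2^j,2^{j+1})$ contribute $\Ot(B2^{j\kappa}\cdot D/2^j)$. Summing over $2^j\le r$ gives the first term. Each remaining unequal pair contributes $\Ot(D/r)$.
\end{proof}

\paragraph{Computing the diameter.}
For a piece $P$, patterns are taken with respect to $z_P$ and restricted to $P$. Their values lie in $[-\Delta,\Delta]$. The algorithm has four steps.

\medskip\noindent\textsf{Step 1.}
Compute the partition of Lemma~\ref{lem:ldd}. Compute the distances from every $z_P$ and from every boundary vertex to all vertices.

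\medskip\noindent\textsf{Step 2.}
For each piece $P$, order all $n$ vertices, which we now call \emph{sources}.
\begin{itemize}
\item If $|\partial P|\ge\rho$ or $|P|\ge n/\rho$, sample $\rho$ vertices of $P$ and compute the distances from them. Sort the sources by their patterns on the sample, as in Lemma~\ref{lem:order}.
\item Otherwise, do the same with a sample of size $|\partial P|$, but only for the sources outside $P$. Break ties lexicographically by the pattern on $\partial P$. Put the sources of $P$ at the end.
\end{itemize}

\noindent\textsf{Step 3.}
Cut the order of each piece $P$ into \emph{blocks} of $k$ sources, padding the last block by repeating its last source. For each block $v_1,\dots,v_k$, compute the patterns $f_t=f_{v_t}$ as follows.

Call $x\in P$ \emph{steady} if $f_1(x)=\dots=f_k(x)$. Step~1 supplies the values $f_t(x)$ for $x\in\partial P$, and the value $f_t(v_t)=-d(v_t,z_P)$ if $v_t\in P$. We call these values \emph{given}. Every other value satisfies
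\begin{equation}\label{eq:bfs}
f_t(x)=1+\min\{f_t(y): y\in P\text{ is adjacent to }x\}.
\end{equation}

We keep pools $Z$ and $Z_0,Z_1,\dots,Z_k$. To \emph{open} a vertex means to give it an array for its $k$ values and to insert it into $Z_0,\dots,Z_k$. Boundary vertices get an array but enter no pool. Initially, we open the interior vertices that are sources of the block, and insert all other interior vertices into $Z$.

For $\ell=-\Delta,\dots,\Delta$, round $\ell$ assigns all values equal to $\ell$. Let $Y_0$ be the set of steady vertices with value $\ell-1$. For $1\le t\le k$, let $Y_t$ be the set of unsteady vertices with $f_t=\ell-1$. These sets are known from the previous round, because $Y_0$ consists of the vertices that received all their values in that round. Operations with an empty set are skipped.
\begin{itemize}
\item \textsf{Step 3a.} Extract from $Z$ by $Y_0$. Record each extracted vertex as steady with value $\ell$.
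\item \textsf{Step 3b.} Extract from $Z$ by $Y_1\cup\dots\cup Y_k$, obtaining a set $X$. Run the rainbow test on $X$ and $Y_1,\dots,Y_k$. Record each vertex that passes as steady with value $\ell$. Open each vertex that fails.
\item \textsf{Step 3c.} Extract from $Z_0$ by $Y_0$, and set all unassigned values of the extracted vertices to $\ell$. For each $t\ge1$, extract from $Z_t$ by $Y_t$, and set $f_t(x)=\ell$ for each extracted $x$ whose value $f_t(x)$ is unassigned. Finally, assign the given values that equal $\ell$.
\end{itemize}
The result is a \emph{table} that stores, for each $x\in P$, either one value or an array of $k$ values.

\medskip\noindent\textsf{Step 4.}
Scan each table once to find the maximum and the sum of every $f_t$ over $P$. Use $d(v,x)=d(v,z_P)+f_v(x)$ to combine the pieces. This gives the eccentricity of every source, the diameter, and the sum of all distances.

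\paragraph{Correctness.}
Only Step~3 needs an argument. Suppose that before round $\ell$, exactly the values smaller than $\ell$ have been assigned, all correctly. An unassigned value $f_t(x)$ is then at least $\ell$. By~\eqref{eq:bfs}, it equals $\ell$ if and only if it is given as $\ell$ or $x$ meets a member of $Y_0\cup Y_t$.

A vertex in $Z$ has no assigned or given values. So the vertices recorded in Steps~3a and~3b are indeed steady with value $\ell$. A vertex that fails the rainbow test has value $\ell$ for some sources but not for all, so it is unsteady. A vertex that stays in $Z$ has no value equal to $\ell$.

An open vertex with $f_t(x)$ unassigned is still in both $Z_0$ and $Z_t$, since extraction from either would have assigned that value. So Step~3c assigns exactly the remaining values equal to $\ell$. This completes the induction.

\paragraph{Running time.}
At most $\rho$ pieces have $|P|\ge n/\rho$. Every other piece samples at most $|\partial P|$ vertices. So Steps~1 and~2 perform $O(n/\sigma+\rho^2)=O(n/\sigma)$ single-source computations. Including the sorting, they take $\Ot(n^2/\sigma)$ expected time.

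A \emph{change} is a vertex $x\in P$ together with two consecutive sources whose patterns differ at $x$. We claim that, with high probability, each piece $P$ has $\Ot(|P|\,n/\rho)$ changes. By Corollary~\ref{cor:patterns}, Lemma~\ref{lem:order} applies with $D=|P|$, $B=\Ot(\sigma^2)$, and $\kappa=3$.
\begin{itemize}
\item In the first case of Step~2, it gives $\Ot(|P|(\sigma^2\rho^2+n/\rho))=\Ot(|P|\,n/\rho)$ changes.
\item In the second case, put $b=|\partial P|$, so that $1\le b<\rho$. For $v\notin P$ and $x\in P$, we have $f_v(x)=\min_{u\in\partial P}(f_v(u)+d(u,x))$. Thus outside sources that agree on $\partial P$ have equal patterns. By the tie-breaking rule and Corollary~\ref{cor:patterns}, we get $M=\Ot(b^3\sigma^2)$. So the outside sources cause $\Ot(|P|\sigma^2b^2)=\Ot(|P|\,n/\rho)$ changes. The sources inside $P$ cause at most $|P|^2\le|P|\,n/\rho$ more.
\end{itemize}
Hence all pieces together have $\Ot(n^2/\rho)$ changes.

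Now consider a block with $\chi$ changes and with $q$ distinct sources in $P$. It has at most $\chi$ unsteady vertices, so at most $\chi+q$ vertices are opened. Over all rounds, the sets $Y_0$ have total size at most $|P|$, and the other sets $Y_t$ have total size at most $k\chi$. Each vertex belongs to $X$ at most once, and at most $\chi$ vertices fail. An unsteady vertex with $j$ changes forms $j+1$ runs over all rounds, so the rainbow tests have at most $2\chi$ runs in total. The block therefore takes expected time
\[
O^*\big((\alpha+\lambda)|P|+(\beta+\lambda k)\chi+k|\partial P|+\lambda kq+k+\sigma\big).
\]
There are $O(n/\sigma)$ pieces with $O(n/k)$ blocks each, and Step~4 is linear in the size of the tables. Summing, the whole algorithm takes expected time
\begin{equation}\label{eq:total}
O^*\left(\frac{n^2}{\sigma}+(\alpha+\lambda)\frac{n^2}{k}+(\beta+\lambda k)\frac{n^2}{\rho}+\lambda kn\right).
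\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:disk}]
Kaplan et al.~\cite{KMRSS20} maintain a planar point set under insertions, deletions, and additively weighted nearest-neighbor queries, in polylogarithmic amortized expected time per operation. This implements a pool of disks with $\lambda=1$: for each $y\in Y$, delete the nearest disk as long as it meets $y$. Lemma~\ref{lem:rainbow-disk} gives $\alpha=1$ and $\beta=k$. Take $\sigma=k=\lceil n^{1/8}\rceil$ and $\rho=\sigma^2$. Then $\sigma^2\rho^3=\sigma^8=\Theta(n)$, and~\eqref{eq:total} is $O^*(n^{15/8})$.
\end{proof}

\section{Exact Distance Oracles}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
For the first statement, keep the tables of Step~3. For each piece $P$ and each source $v$, also keep $d(v,z_P)$ and the position of $v$ in the order of $P$. To answer a query $(v,x)$, find the piece $P$ of $x$ and the block of $v$, read $f_v(x)$ from its table, and add $d(v,z_P)$. This takes $O(1)$ time.

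For the second statement, let $b=\lceil n^{1/6}\rceil$. Cut an Euler tour of a spanning tree of $G$ into $O(n/b)$ walks of at most $b$ vertices. Each walk stays within distance $b$ of its first vertex $z$. By Corollary~\ref{cor:patterns}, it carries $O(b^5)$ patterns. Store each of them as an array. For each walk and each vertex $v$, store $d(v,z)$ and a pointer to the pattern of $v$. Each vertex also records one of its positions on the tour. A query takes $O(1)$ time, and the size is $O((n/b)(n+b^6))=O(n^{11/6})$.
\end{proof}

\section{Rainbow Tests for Disks}

In this section we prove Lemma~\ref{lem:rainbow-disk}. If some $Y_t$ is empty, then every object fails, so assume otherwise. For a disk $y$ with center $c_y$ and radius $r_y$, put $\delta_y(p)=\|p-c_y\|-r_y$. A disk $x$ passes if and only if $\Phi(c_x)\le r_x$, where
\[
\Phi(p)=\max_{1\le t\le k}\ \min_{y\in Y_t}\delta_y(p).
\]
We will cut the plane into $O^*(kN)$ simple cells, on each of which $\Phi$ is a single known $\delta_y$.

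\paragraph{A shallow tree.}
Build a tree with leaves $1,\dots,k$, with $O(k)$ nodes, degree $O(n^\eps)$, and depth $O(1/\eps)$. Identify each node with the interval of leaves below it. Split the interval of each run into $O^*(1)$ nodes. For each such node $\nu$, put a copy of the disk in a set $A_\nu$. There are $O^*(N)$ copies, and we regard $Y_t$ as the set of copies $\bigcup_{\nu\ni t}A_\nu$.

Number the copies. A copy $z$ \emph{beats} a copy $y$ at $p$ if $\delta_z(p)<\delta_y(p)$, or if the two values are equal and $z$ has the smaller number. At each point $p$, take the best copy of each $Y_t$, and let $y^*(p)$ be the worst of these. Then $\Phi(p)=\delta_{y^*(p)}(p)$.

\paragraph{The view from one disk.}
Fix a copy $y\in A_\mu$, and use polar coordinates $(r,\theta)$ around $c_y$. Along a ray, $\delta_y$ grows at rate $1$, and every $\delta_z$ grows at rate at most $1$. So once $z$ beats $y$, it does so on the rest of the ray.

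For each node $\nu$, let $g_\nu(\theta)\in[0,\infty]$ be the supremum of the radii $r$ at which no member of $A_\mu\cup A_\nu$ beats $y$. It is $0$ if there is no such radius. This function describes the cell of $y$ in the additively weighted Voronoi diagram of $A_\mu\cup A_\nu$. Define
\[
\hi_y=\max_{t\in\mu}\ \min_{\nu\ni t} g_\nu,
\qquad
\lo_y=\max_{t\notin\mu}\ \min_{\nu\ni t} g_\nu,
\]
where an empty maximum is $0$.

\begin{lemma}\label{lem:view}
Let $p=(r,\theta)$. If $\lo_y(\theta)<r<\hi_y(\theta)$, then $y^*(p)=y$. If $y^*(p)=y$, then $\lo_y(\theta)\le r\le\hi_y(\theta)$.
\end{lemma}

\begin{proof}
The value $\min_{\nu\ni t}g_\nu(\theta)$ is the radius at which members of $A_\mu\cup Y_t$ begin to beat $y$.

Suppose that $r<\hi_y(\theta)$. Then $y$ is the best copy of some $Y_t$ with $t\in\mu$. In particular, no member of $A_\mu$ beats $y$. Every $Y_{t'}$ with $t'\in\mu$ contains $y$, so its best copy is at least as good as $y$. If also $r>\lo_y(\theta)$, then every $Y_{t'}$ with $t'\notin\mu$ has a member that beats $y$. Hence $y^*(p)=y$.

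Conversely, suppose that $y^*(p)=y$. Then $y$ is the best copy of some $Y_t$, and necessarily $t\in\mu$. This gives $r\le\hi_y(\theta)$. For $t'\notin\mu$, the best copy of $Y_{t'}$ is different from $y$, so it beats $y$. This gives $r\ge\lo_y(\theta)$.
\end{proof}

\paragraph{Running time.}
The additively weighted Voronoi diagram of $m$ disks has size $O(m)$ and can be built in $O(m\log m)$ time~\cite{For87}. We build it for $A_\mu\cup A_\nu$, for all pairs of nodes with $A_\mu\neq\varnothing$. This gives all the functions $g_\nu$, for all copies $y$, in total time and size
\[
\sum_{\mu,\nu}\Ot(|A_\mu|+|A_\nu|)=O^*(kN).
\]
Their pieces are arcs of hyperbolas and lines, or the constants $0$ and $\infty$.

For each $y$, we compute $\hi_y$ and $\lo_y$ from the bottom of the tree upward. At a leaf $\nu$ the function is $g_\nu$. At an inner node $\nu$, it is the minimum of $g_\nu$ and the maximum of the functions of the children. Subtrees with no leaf in the relevant index set are omitted. An upper or lower envelope of $m$ algebraic pieces of constant degree has $\Ot(m)$ pieces and takes $\Ot(m)$ time~\cite{SA95}. Since the tree has constant depth, the total size and time remain $O^*(kN)$.

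Cut each region $\{\lo_y<r<\hi_y\}$ by rays, at the breakpoints and crossings of the two functions. This gives $O^*(kN)$ cells of constant complexity. By Lemma~\ref{lem:view}, they are disjoint and cover the plane except for finitely many curves. So their closures cover the plane. Since $\Phi$ is continuous, it equals $\delta_y$ on the closure of each cell of $y$. One plane sweep locates all centers $c_x$ among these cells in $O^*(kN+|X|)$ time. This proves Lemma~\ref{lem:rainbow-disk}.

\section{Extension to Pseudo-Disk Graphs}

It remains to supply first neighbors, pools, and rainbow tests for pseudo-disks of constant complexity. We use the following fact twice. Put a set $A$ of objects in random order, and let $A^j$ consist of its first $2^j$ members, or all of $A$ if there are fewer. Then, with high probability,
\begin{equation}\label{eq:doubling}
\text{every $x\in V$ that meets no member of $A^{j-1}$ meets $O(\log n)$ members of $A^j$.}
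\end{equation}
Indeed, given $A^j$, the set $A^{j-1}$ is a random subset of at least half its size. So it avoids $u$ specified members with probability at most $2^{-u}$. For $j=0$ the conclusion is trivial.

\subsection{Finding first neighbors}

Batched intersection tests are also central to the search algorithm of~\cite{BJL26}. We give a direct proof of the version that we need.

\begin{lemma}\label{lem:first}
Given $X\subseteq V$ and an ordered set $Y\subseteq V$, we can find for each $x\in X$ the first member of $Y$ that it meets, if any, in $\Ot(|X|+|Y|)$ expected time.
\end{lemma}

\begin{proof}
It suffices to decide for each $x$ whether it meets some member of $Y$. We can then split $Y$ into halves, send each $x$ to the first half that it meets, and recurse, losing a logarithmic factor. In the decision problem, we may assume that no object belongs to both $X$ and $Y$.

The union of $m$ pseudo-disks of constant complexity has complexity $O(m)$, and divide and conquer computes it in $\Ot(m)$ time~\cite{KLPS86}. Put $Y$ in random order. For $j=0,1,\dots$, we find and discard the members of $X$ that meet the union $U$ of $Y^j$. By~\eqref{eq:doubling}, every $x$ still present in round $j$ meets $O(\log n)$ members of $Y^j$. Hence it meets $O(\log^2n)$ edges of the boundary of $U$.

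Now $x$ meets $U$ if and only if a fixed point of $x$ lies in $U$, or $x$ meets one of these edges. The first condition is tested by point location. For the second, build a balanced binary tree on the remaining objects of $X$, and store at each node the union of the objects below it. Send the edges down from the root, passing each edge to every child whose union it meets.

Suppose that a set $E$ of edges is tested against the union $U'$ of $m$ objects. The edges of $E$ do not cross each other. Each crossing with the boundary of $U'$ is a vertex of the union of those $m$ objects and the at most $|E|$ objects that contribute the edges. So there are $O(|E|+m)$ crossings, and a plane sweep performs the test in $\Ot(|E|+m)$ time.

An edge reaches a node other than the root only if it meets an object below that node. So each level below the root receives $\Ot(|X|)$ edges, and a round takes $\Ot(|X|+|Y|)$ time.
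\end{proof}

\subsection{Rainbow tests for pseudo-disks}

We first show how to confirm many intersections with one query.

\begin{lemma}\label{lem:count}
A set of $m$ pseudo-disks of $V$ can be preprocessed in $O^*(m^{3/2})$ expected time so that, given another $y\in V$, we can count the members that meet $y$ in $O^*(m^{1/2})$ time.
\end{lemma}

\begin{proof}
We use three known planar counting structures for objects of constant complexity. Each has preprocessing time $O^*(m^{3/2})$ and query time $O^*(m^{1/2})$, or better. They count:
\begin{itemize}
\item the intersection points of a query algebraic arc with $m$ given arcs~\cite{CCZ24};
\item the sets that contain a query point, among $m$ given semialgebraic sets~\cite{CCZ24};
\item the points that lie in a query semialgebraic set, among $m$ given points~\cite{AM94}.
\end{itemize}

Choose a generic vertical direction. Cut each boundary into $O(1)$ monotone arcs. An arc is a \emph{top} arc if the region lies just below it, and a \emph{bottom} arc otherwise. A \emph{turning point} is a point where a top arc and a bottom arc of a region meet. Its sign is $+1$ if the region lies locally between the two arcs, and $-1$ otherwise. Sweeping a vertical line from the left and from the right shows that the signs sum to twice the Euler characteristic. So for a Jordan domain they sum to $2$.

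For two pseudo-disks, $x\cap y$ is empty or is a Jordan domain. Its turning points are those of $x$ inside $y$, those of $y$ inside $x$, and the crossings of a top arc of one with a bottom arc of the other. The crossings have sign $+1$. Therefore
\[
2\cdot[x\cap y\ne\varnothing]=\#\{\text{top--bottom crossings}\}
+\sum_{p\text{ of }x}\operatorname{sign}(p)\,[p\in y]
+\sum_{p\text{ of }y}\operatorname{sign}(p)\,[p\in x],
\]
where the sums are over turning points. Summed over the members $x$, the right side is evaluated by $O(1)$ queries to the three structures.
\end{proof}

Now consider a rainbow test, and put the objects of $Y_1\cup\dots\cup Y_k$ in random order. The \emph{witness} $w_t(x)$ is the first member of $Y_t$ that meets $x$, or $\bot$ if there is none.

\begin{lemma}\label{lem:witness}
With high probability, for every $i\ge1$ and all indices $t_1,\dots,t_i$, the tuple $(w_{t_1}(x),\dots,w_{t_i}(x))$ takes $\Ot(Ni^2)$ values as $x$ ranges over $X$.
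\end{lemma}

\begin{proof}
Build a balanced binary tree on $1,\dots,k$. Split each run into $O(\log k)$ nodes, and put its object in a set $A_\nu$ for each of these nodes. Let $w_\nu(x)$ be the first member of $A_\nu$ that meets $x$, or $\bot$. Then $w_t(x)$ is the first of the objects $w_\nu(x)$ with $\nu\ni t$. Let $\mathcal N$ be the set of the $\Ot(i)$ nodes that contain one of $t_1,\dots,t_i$. It suffices to count the tuples $(w_\nu(x))_{\nu\in\mathcal N}$.

Take as items the $\Ot(N)$ pairs $(y,\nu)$ with $\nu\in\mathcal N$ and $y\in A_\nu$. For $x\in X$, let
\[
F(x)=\{(y,\nu): y\text{ meets }x\},\qquad K(x)=\{(w_\nu(x),\nu): \nu\in\mathcal N,\ w_\nu(x)\ne\bot\}.
\]
Let $\Gamma$ join two items whenever some $K(x)$ contains both.

We claim that $\Gamma$ is $\Ot(i)$-degenerate. Let $L$ be any set of items, and put $L_\nu=\{y:(y,\nu)\in L\}$. Consider the edges within $L$ between the items of two nodes $\nu$ and $\nu'$. At most $|L_\nu|$ of them join two items with the same object.

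Any other such edge comes from some $x$. Let $j$ and $j'$ be minimal with $w_\nu(x)\in A_\nu^j$ and $w_{\nu'}(x)\in A_{\nu'}^{j'}$. By~\eqref{eq:doubling}, the object $x$ meets $O(\log n)$ members of
\[
J=(L_\nu\cap A_\nu^j)\cup(L_{\nu'}\cap A_{\nu'}^{j'}).
\]
So the two witnesses are $O(\log n)$-close in $J$. There are $O(\log^2n)$ choices of $(j,j')$, and each pair of objects gives at most two edges. By Lemma~\ref{lem:close}, there are thus $\Ot(|L_\nu|+|L_{\nu'}|)$ edges for these two nodes. Summing over all pairs of nodes gives $\Ot(i\,|L|)$ edges, which proves the claim.

It follows that $\Gamma$ has $\Ot(Ni^2)$ vertices, edges, and triangles. By Lemma~\ref{lem:simulate}, with all weights $0$ and $\ell=1$, the sets $F(x)$ all occur in one gossip process. Each $K(x)$ is a clique contained in $F(x)$. Lemma~\ref{lem:sandwich} gives a family of $\Ot(Ni^2)$ sets that contains, for each $x$, a set $S$ with $K(x)\subseteq S\subseteq F(x)$. This set determines the tuple of $x$: the witness $w_\nu(x)$ is the first $y$ with $(y,\nu)\in S$, and it is $\bot$ if there is no such $y$.
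\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rainbow-pseudo}]
Let $s=\lceil k^{2/3}\rceil$. The algorithm has three steps.
\begin{itemize}
\item \textsf{Step 1.} Sample $s$ indices. Compute the witnesses of all $x\in X$ at these indices by Lemma~\ref{lem:first}, and sort $X$ lexicographically by them.

\item \textsf{Step 2.} Cut the sorted list into $\lceil|X|/s\rceil$ \emph{chunks} of at most $s$ objects. Build the structure of Lemma~\ref{lem:count} for every dyadic interval of every chunk. Given $y$ and a position, a binary search now finds the first object from that position on that misses $y$, or the end of the chunk. We call this a \emph{jump}. It takes $O^*(\sqrt s)$ time.

\item \textsf{Step 3.} For each $t$, put a pointer at the start of every chunk. Repeat the following until all pointers have left their chunks. Compute $w_t(x)$ for all objects $x$ under a pointer, with one application of Lemma~\ref{lem:first}. If $w_t(x)=\bot$, mark $x$ as failing and advance its pointer by one. Otherwise, advance the pointer by a jump with $y=w_t(x)$.
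\end{itemize}
For each $t$, every object is either shown to meet a member of $Y_t$, or shown to meet none. So the unmarked objects are exactly those that pass.

Since $|Y_t|\le N$, Step~1 takes $\Ot(s(|X|+N))$ expected time. Step~2 takes $O^*(\sqrt s\,|X|)$. Step~3 has at most $s$ repetitions for each $t$. So its applications of Lemma~\ref{lem:first} cost $\Ot(ksN)$, plus $\Ot(1)$ for each pointer move. At most $k\varphi$ moves are due to $\bot$.

A jump with $y=w_t(x)$ passes over all immediately following objects of the chunk that have the same witness. So the number of jumps for index $t$ is at most the number of chunks plus the number of consecutive pairs with different witnesses at $t$. Apply Lemma~\ref{lem:order} to the vectors $(w_1(x),\dots,w_k(x))$, with $D=k$ and $r=s$. Lemma~\ref{lem:witness} allows $B=\Ot(N)$ and $\kappa=2$. Thus, with high probability, there are $\Ot(k(Ns+|X|/s))$ jumps in all. They take time
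\[
O^*\big(kNs^{3/2}+k|X|/\sqrt s\big)=O^*\big(k^2N+k^{2/3}|X|\big).\qedhere
\]
\end{proof}

\subsection{Exact diameter for pseudo-disks}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
We run the algorithm of Section~\ref{sec:diameter}. Store each pool as a list, and perform each extraction from scratch by Lemma~\ref{lem:first}. A pool undergoes $O(\Delta)$ extractions, so we may take $\lambda=\sigma$. Lemma~\ref{lem:rainbow-pseudo} gives $\alpha=k^{2/3}$ and $\beta=k^2$. Choose
\[
\sigma=\lceil n^{1/23}\rceil,\qquad k=\sigma^3,\qquad \rho=\sigma^7.
\]
Then $\sigma^2\rho^3=\sigma^{23}=\Theta(n)$. Moreover, $(\alpha+\lambda)/k=O(1/\sigma)$, $(\beta+\lambda k)/\rho=O(1/\sigma)$, and $\lambda kn=\sigma^4n$. So~\eqref{eq:total} is $O^*(n^2/\sigma)=O^*(n^{2-1/23})$.
\end{proof}

\section{Open Problems}

The bound of Theorem~\ref{thm:cubic} is tight, but we have no evidence that either running time is. Disk graphs contain all planar graphs, where better exponents are known. A rainbow test for disks in $O^*(|X|+N)$ time would remove one of the losses in our analysis, and it would be enough to handle the instances that arise from balls. For pseudo-disks, our exact algorithm is slower than the $+2$-approximation of~\cite{BJL26}. Can the exponent $15/8$ be reached for them as well? Finally, Lemma~\ref{lem:count} uses the algebraic description of the boundaries. It would be interesting to replace it by a method that needs only topological operations on the curves.

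\end{document}
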